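\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,hyperref}

\newtheorem{theo}{Theorem}[section]
\newtheorem{cor}[theo]{Corollary}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}
\theoremstyle{remark}
\newtheorem{problem}[theo]{Problem}

\newcommand{\Fq}{\mathbb F_q}
\newcommand{\A}{\mathbb A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\ev}{\operatorname{ev}}

\begin{document}

\title[Discrete restriction over function fields]{Discrete restriction over function fields of large characteristic via bend-and-break}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the discrete restriction conjecture for polynomial curves over $\Fq[t]$ when the characteristic $p$ is large. At the critical exponent the loss is $N^{O(1/\log p)}$, and at each larger exponent there is no loss once $p$ is large enough. Special cases are the $L^8$ Strichartz estimate for the Airy curve and the $L^{2k}$ estimate for $k$th powers with arbitrary coefficients. We view the solutions of the underlying equations as points of a variety over $\Fq$. By bend-and-break, solutions on components of large dimension lie on $\A^1$-curves of bounded degree, and a volume estimate confines these curves to a hypersurface.
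\end{abstract}

\maketitle

\section{Introduction}

The discrete restriction conjecture for a polynomial curve $\phi=(\phi_1,\dots,\phi_r)$ predicts that
\begin{equation}\label{integer-conj}
\Bigl\| \sum_{a=1}^N c(a) e^{2\pi i \alpha\cdot\phi(a)} \Bigr\|_{L^\rho([0,1]^r)} \ll_{\phi,\rho,\epsilon} N^\epsilon \max(1,N^{\frac12-\frac K\rho}) \|c\|_2
\end{equation}
for all complex coefficients $c(a)$, all $\rho\geq 2$ and all $\epsilon>0$. Here $\phi_j\in\mathbb Z[x]$ has degree $k_j$, and
\begin{equation}\label{degrees}
1\leq k_1<\dots<k_r=k,\qquad k\geq 2,\qquad K=k_1+\dots+k_r.
\end{equation}
The case of the critical exponent $\rho=2K$ implies all the others. We call $\phi$ \emph{complete} if its degrees are $1,2,\dots,k$, and \emph{incomplete} otherwise.

Bourgain studied \eqref{integer-conj} for $(x,x^2)$ and $(x,x^3)$ in his work on the periodic Schr\"odinger and KdV equations~\cite{BourgainNLS,BourgainKdV}. Hughes and Wooley~\cite[Conjectures 1.1, 3.3 and 4.2]{HW} stated it for $r\leq2$ and $k\geq3$, even with $\epsilon=0$. For complete curves it is a theorem of Bourgain, Demeter, and Guth~\cite{BDG} and of Wooley~\cite{Wooley}. For general curves these methods give the ranges $\rho\leq r(r+1)$ and $\rho\geq k(k+1)$; see \cite{Wooley} and \cite{LaiDing}. Much less is known in between. For the Airy curve $(x,x^3)$, Hughes and Wooley~\cite[Theorem 1.2]{HW} proved \eqref{integer-conj} for $\rho\geq10$. At the critical exponent $8$ the best bound we know of, due to Lai and Wu~\cite{LaiWu}, has $N^{1/16-1/380000+\epsilon}$ in place of $N^\epsilon$. For $\phi=x^k$, the critical case with all $c(a)=1$ is already the well-known Hypothesis $\mathrm K^*$ in Waring's problem.

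The same question can be asked with $\mathbb Z$ replaced by $\Fq[t]$, where $q$ is a power of a prime $p$. Give $\Fq((1/t))$ the absolute value with $|t|=q$, and give $\mathbb T=\Fq((1/t))/\Fq[t]$ its Haar probability measure. Let $e(\theta)$ be a fixed nontrivial additive character of $\Fq$ evaluated at the coefficient of $t^{-1}$ in $\theta$. For $n\geq1$ let $\cP_n$ be the set of polynomials of degree $<n$. We always write $N=q^n$.

\begin{problem}
Let $\phi_1,\dots,\phi_r\in\Fq[t][x]$ have degrees \eqref{degrees} in $x$, and for $c\colon\cP_n\to\mathbb C$ and $\alpha\in\mathbb T^r$ put
\[ \cE c(\alpha)=\sum_{a\in\cP_n}c(a)e(\alpha\cdot\phi(a)).\]
For each $\rho\geq2$ prove, with $\epsilon\geq 0$ as small as possible and a constant independent of $n$ and $c$, that
\begin{equation}\label{poly-conj}
\|\cE c\|_{L^\rho(\mathbb T^r)}\ll N^\epsilon\max(1,N^{\frac12-\frac K\rho})\|c\|_2 .
\end{equation}
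\end{problem}

Wooley's method applies here when $p>k$ \cite[\S17]{Wooley}. It allows every $\epsilon>0$, in the same two ranges of $\rho$ as over the integers. For $\phi=x^k$ and constant coefficients, Hase-Liu~\cite{HaseLiu} obtained the asymptotic formula in Waring's problem with more than $2k$ variables when $p$ and $q$ are large.

We treat every curve, every exponent and arbitrary coefficients, with an $\epsilon$ that tends to $0$ as $p$ grows. Let
\[\eta=K(K+1)\frac{\log k}{\log p}.\]

\begin{theo}\label{intro-critical}
For every finite field $\Fq$, all $\phi_1,\dots,\phi_r\in\Fq[t][x]$ of degrees \eqref{degrees}, all $n\geq1$ and $\rho\geq2$, and all $c\colon\cP_n\to\mathbb C$, we have
\[\|\cE c\|_{L^\rho(\mathbb T^r)}\leq 2q\,(1+\log N)^{\frac12}\,N^{\frac{\eta}{2K}}\max(1,N^{\frac12-\frac K\rho})\|c\|_2 .\]
In particular, for each $\epsilon>0$, \eqref{poly-conj} holds for all $\rho\geq 2$ whenever $p>k^{(K+1)/(2\epsilon)}$.
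\end{theo}

Above the critical exponent we can take $\epsilon=0$.

\begin{theo}\label{intro-lossless}
Let $\rho>2K$. If $p$ is sufficiently large in terms of $k_1,\dots,k_r$ and $\rho$, then for all $\phi$, $n$ and $c$ as in Theorem \ref{intro-critical},
\[\|\cE c\|_{L^\rho(\mathbb T^r)}\ll_{q,\phi,\rho}N^{\frac12-\frac K\rho}\|c\|_2 .\]
\end{theo}

For $(x,x^3)$ these theorems give the $L^8$ estimate and the lossless estimate for $\rho>8$, where \cite[Theorem 1.2]{HW} needs $\rho\geq10$ and $\rho>10$ over the integers. For $x^3$ the threshold is $6$, against $8$ in \cite[Theorem 4.1]{HW}. For $x^k$ it is $2k$, against $k(k+1)$ in \cite{LaiDing}.

The order of quantifiers matters. For a single field $\Fq$, Theorem \ref{intro-critical} loses a fixed power of $N$, and we do not prove \eqref{poly-conj} for that field with every $\epsilon>0$. In particular Theorem \ref{intro-critical} is mainly of interest for incomplete curves.

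Both theorems come from a counting result that holds over any global function field. For a finite set $A$, let $J_s(A)$ be the number of $\mathbf x\in A^{2s}$ with
\begin{equation}\label{system}
\phi_j(x_1)+\dots+\phi_j(x_s)=\phi_j(x_{s+1})+\dots+\phi_j(x_{2s})\qquad(1\leq j\leq r).
\end{equation}

\begin{theo}\label{intro-curve}
Let $C$ be a smooth projective geometrically irreducible curve over $\Fq$ with function field $F$, and let $\phi_1,\dots,\phi_r\in F[x]$ have degrees \eqref{degrees}. Let $n\geq1$, let $D$ be a divisor on $C$ of degree $<n$, and let $A$ be a nonempty subset of $H^0(C,\cO(D))\subset F$. Then
\begin{equation}\label{energy-critical}
J_K(A)\leq(2q)^{2K}N^\eta|A|^K .
\end{equation}
If $\phi$ is incomplete and $1\leq s<K$, then also
\begin{equation}\label{energy-subcritical}
J_s(A)\leq(2q)^{2K}\bigl(|A|^s+N^\eta|A|^{s-1}\bigr).
\end{equation}
\end{theo}

These bounds do not depend on the genus of $C$ or on the coefficients of $\phi$.

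Taking $A=\cP_n$, we get the exact order of magnitude of the number of solutions of an incomplete Vinogradov system, except when $s=K$.

\begin{cor}\label{intro-vinogradov}
Let $\phi_1,\dots,\phi_r\in\Fq[t][x]$ have degrees \eqref{degrees}, with $\phi$ incomplete. If $p$ is sufficiently large in terms of $k$, then for every positive integer $s\neq K$,
\[J_s(\cP_n)\asymp_{q,\phi,s}N^s+N^{2s-K}.\]
\end{cor}

\subsection{Outline of proof}
The bound \eqref{energy-critical} would be immediate if each system
\begin{equation}\label{outline-fiber}
\pm\phi(x_1)\pm\dots\pm\phi(x_K)=f
\end{equation}
had $O(N^\eta)$ solutions. This is false. For $\phi=x^k$ and positive signs it is the analogue of Hardy and Littlewood's Hypothesis K, which Mahler~\cite{Mahler} disproved for cubes by a polynomial parametrization. We show that such parametrizations are the only obstruction.

As in the work of Pugin~\cite{Pugin} and Sawin~\cite{Sawin} on exponential sums, we regard $H^0(C,\cO(D))$ as an affine space over $\Fq$ and reduce to a dimension bound, at the cost of a factor exponential in $n$. Here the reduction is B\'ezout's inequality. In \S\ref{s-count} we show that a solution of \eqref{outline-fiber} on a component of large dimension lies on an $\A^1$-curve of bounded degree in the variety \eqref{outline-fiber}. This is an affine form of Mori's bend-and-break with many fixed points, as used by Miyaoka and Mori~\cite{MM}. The limiting construction of the curve is close to that in the work of Jelonek and Laso\'n~\cite{JL} on non-proper polynomial maps.

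In \S\ref{s-curves} we show that, for suitable signs, all these $\A^1$-curves lie in one hypersurface, independent of $f$. The guiding fact is that log Calabi--Yau varieties in characteristic zero are not covered by $\A^1$-curves. Our varieties can be singular at infinity, so we argue with volumes instead, following the method of Arkhipov, Chubarikov, and Karatsuba~\cite[Chapter 1]{ACK} for singular integrals. We need $p$ to be large in order to rule out inseparable covering families.

Consequently, in a solution of \eqref{system} with $s=K$, any $K$ variables with suitable signs are nearly determined by the other $K$, unless they satisfy a fixed polynomial relation. The locus where all these relations hold has dimension at most $K$, so it contains only $O(|A|^K)$ points of $A^{2K}$.

In \S\ref{s-lossless} we remove the loss for $\rho>2K$. Arguments of this type go back to Bourgain~\cite{BourgainNLS}; see also Henriot and Hughes~\cite{HH}. Like them, we use Weyl's inequality to reduce to major arcs. We then move the major arcs to a much smaller value of $N$ and apply the critical estimate there, in the spirit of Tao's $\epsilon$-removal lemma~\cite{Tao}.

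\section{Preliminaries}

\subsection{Algebraic geometry}
In this subsection we work over an algebraically closed field of characteristic $p$. The \emph{degree} of a closed subset of affine space is the sum of the degrees of all its irreducible components. We use three standard facts, found in \cite[\S2]{Heintz}:
\begin{itemize}
\item $\deg(V\cap W)\leq\deg V\deg W$ (B\'ezout's inequality).
\item The closure of the image of $V$ under a linear map has degree at most $\deg V$.
\item A proper closed subset $V$ lies in the zero set of a nonzero polynomial of degree at most $\deg V$.
\end{itemize}
The next two lemmas are also well known.

\begin{lemma}\label{bezout}
Let $V\subseteq\A^m$ be irreducible and closed, of dimension $j$.
\begin{enumerate}
\item If $Z$ is defined by any number of polynomials of degree at most $\Delta$, where $\Delta\geq1$, then $\deg(V\cap Z)\leq\Delta^j\deg V$.
\item For any nonempty finite set $A$ of scalars, $|V\cap A^m|\leq|A|^j\deg V$.
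\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) is clear if $j=0$ or $V\subseteq Z$. Otherwise some equation of $Z$ cuts $V$ in components of dimension $j-1$ and total degree at most $\Delta\deg V$, and we apply induction to each of them. Part (2) is the case $Z=A^m$, $\Delta=|A|$.
\end{proof}

\begin{lemma}\label{separable}
Let $W\subseteq\A^m$ be irreducible and closed, with $\deg W<p$. If the projection from $W$ to the first $K$ coordinates is dominant, then its differential is surjective at a general point of $W$.
\end{lemma}

\begin{proof}
Add further coordinates to the first $K$ to obtain a transcendence basis $y_1,\dots,y_w$ of the function field of $W$. Choose polynomials $g_1,\dots,g_\delta$ that form a basis of this field over the subfield generated by the $y_i$. The products of the $g_i$ with monomials in $y_1,\dots,y_w$ are linearly independent on $W$. Hence the polynomials of degree $\leq l$ span a space of functions on $W$ of dimension at least $(\delta+o(1))l^w/w!$. It follows that $\delta\leq\deg W<p$. So the extension is separable, and $dy_1,\dots,dy_w$ are independent at a general point.
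\end{proof}

\subsection{Oscillatory integrals}\label{ss-local}
Let $E$ be a local field of characteristic $p>k$ with ring of integers $\cO_E$ and residue field of size $Q$. Normalize the absolute value so that a uniformizer has size $1/Q$, and Haar measure so that $\cO_E$ has volume $1$. For $R\in Q^{\mathbb Z}$, the disc $B(c,R)=\{x\in E \mid |x-c|\leq R\}$ then has volume $R$. All radii will lie in $Q^{\mathbb Z}$. Fix a character $\psi$ of $E$ that is trivial on $\cO_E$ and nontrivial on $B(0,Q)$.

Let $P\in E[x]$ have degree at most $k$. We call $B(c,R)$ \emph{flat} for $P$ if $|P^{(j)}(c)|\leq R^{-j}$ for all $j\geq1$. Since $|j!|=1$ for $j\leq k$, Taylor's formula shows that this does not depend on the choice of center $c$. The following is a form of van der Corput's lemma.

\begin{lemma}\label{vdc}
\begin{enumerate}
\item If $B(c,R)$ is not flat and $P'$ has no zero in $\overline E$ at distance $\leq R$ from $c$, then $\int_{B(c,R)}\psi(P(x))\,dx=0$.
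\item If $B$ is a disc and $R$ is the largest radius of a flat disc contained in $B$, then $|\int_B\psi(P(x))\,dx|\leq kQR$.
\end{enumerate}
\end{lemma}

\begin{proof}
In (1), factoring $P'$ over $\overline E$ gives $|P^{(j)}(c)|R^j<|P'(c)|R$ for $j\geq2$. As the disc is not flat, $|P'(c)|R>1$. By Hensel's lemma $P$ maps $B(c,R)$ bijectively onto a disc of radius $|P'(c)|R$, scaling measure by a constant. The integral of $\psi$ over that disc vanishes.

In (2) we may assume $B$ is not flat, so that $P'\neq0$. Partition $B$ into discs of radius $QR$, none of which is flat. Each zero of $P'$ is within distance $QR$ of the center of at most one of them. By (1), at most $k-1$ of these discs contribute to the integral.
\end{proof}

\section{$\A^1$-curves in the fibers}\label{s-curves}

In this section and the next, $C$, $F$ and $\phi$ are as in Theorem \ref{intro-curve}. An \emph{$\A^1$-curve of degree $\leq d$} in a closed subset $X\subseteq\A^s$ is a nonconstant map $\gamma\colon\A^1\to X$ given by polynomials of degree $\leq d$, with coefficients in an algebraic closure of the ground field. If it passes through a point, we may translate the parameter so that this point is $\gamma(0)$.

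For signs $\sigma=(\sigma_1,\dots,\sigma_s)\in\{\pm1\}^s$, define $\Phi_\sigma\colon\A^s\to\A^r$ by
\[\Phi_\sigma(\mathbf x)=\sigma_1\phi(x_1)+\dots+\sigma_s\phi(x_s).\]
We call $\sigma$ \emph{admissible} if either $s=K$ and $\sum_i\sigma_i\neq0$, or $s\leq K$ and $\phi$ is incomplete.

Rescaling $\phi_j$ or adding a constant to it only relabels the fibers of $\Phi_\sigma$. In this section we therefore assume that each $\phi_j$ is monic with $\phi_j(0)=0$. We also fix an integer $d\geq1$ and assume $p>k^{Kd}$. In particular $p$ exceeds each of $k$, $K$ and $d$.

We first show that a tube around a fiber has small volume. We use the maximum norm on vectors.

\begin{lemma}\label{volume}
Let $\sigma\in\{\pm1\}^K$ be admissible, let $E$ be a local field containing $F$, and let $f\in E^r$. Then, as $T\to\infty$ with everything else fixed,
\[\vol\{\mathbf x\in E^K \mid |\mathbf x|\leq T,\ |\Phi_\sigma(\mathbf x)-f|\leq1\}\ll(\log T)^3 .\]
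\end{lemma}

\begin{proof}
It suffices to bound the contribution of the shell $|\mathbf x|=T$ by $O((\log T)^2)$, for $T\in Q^{\mathbb Z}$ larger than $Q$, than $|f|$, and than the absolute values of the coefficients of $\phi$. The shell is a union of at most $Q^K$ products $B_1\times\dots\times B_K$ of discs of radius $T/Q$. Fix one such product. Writing $P_\beta=\sum_j\beta_j\phi_j$, its contribution is, by orthogonality,
\begin{equation}\label{fourier}
\int_{\cO_E^r}\psi(-\beta\cdot f)\prod_{i=1}^K\Bigl(\int_{B_i}\psi(\sigma_iP_\beta(x))\,dx\Bigr)d\beta .
\end{equation}

Let $\mathcal B$ be the set of $\beta\in\cO_E^r$ for which none of the $K$ inner integrals vanishes. Let $R(\beta)$ be the largest radius of a disc that is flat for $P_\beta$ and lies in one of the $B_i$. By Lemma \ref{vdc}(2), \eqref{fourier} is $O(\int_{\mathcal B}R(\beta)^Kd\beta)$. For $|c|\leq T$ we have $|P_\beta^{(j)}(c)|\leq T^{k}$, so $T^{-k}\leq R(\beta)\leq T$. Thus $R(\beta)$ takes $O(\log T)$ values, and it is enough to prove for each such value $R$ that
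\begin{equation}\label{level}
\vol\{\beta\in\mathcal B \mid R(\beta)=R\}\ll R^{-K}\log T .
\end{equation}
We do this by summing over the possible flat discs $B(c,R)$. Write
\[P_\beta(x)=\sum_jb_j(x-c)^j,\]
so that the $b_j$ are linear forms in $\beta$, and flatness means $|b_j|\leq R^{-j}$ for $j\geq1$. The matrix expressing $b_{k_1},\dots,b_{k_r}$ in terms of $\beta_1,\dots,\beta_r$ is triangular with ones on the diagonal.

Suppose first that $\phi$ is incomplete. Setting $k_0=0$, there is an index $l$ with $k_l-1>k_{l-1}$. If we replace $b_{k_l}$ by $b_{k_l-1}$, the matrix remains triangular. Its $l$th diagonal entry becomes $k_lc+a$, where $a$ is the coefficient of $x^{k_l-1}$ in $\phi_l$. Choose the center of each disc so that $|k_lc+a|\geq R$. The set of $\beta$ for which $B(c,R)$ is flat then has volume at most
\[R^{-K}\frac{R}{|k_lc+a|}.\]
At most $Q^j$ discs have $|k_lc+a|=Q^jR$, and $0\leq j\ll\log T$. This gives \eqref{level}.

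Suppose next that $\phi$ is complete, so that $\phi_1=x$ and $\sum_i\sigma_i$ is nonzero in $\mathbb F_p$. If all the $B_i$ are equal, then on their product
\[\Bigl|\sum_i\sigma_ix_i\Bigr|=\Bigl|x_1\sum_i\sigma_i+\sum_i\sigma_i(x_i-x_1)\Bigr|=T,\]
and this product contributes nothing. So assume they are not all equal. Let $\beta\in\mathcal B$, let $B(c,R)\subseteq B_i$ be flat, and choose $B_{i'}\neq B_i$. We claim that
\begin{equation}\label{top-coefficient}
|b_k|\leq QR^{1-k}/T .
\end{equation}
If not, then for $y\in\overline E$ with $|y-c|=T$ the term $kb_k(y-c)^{k-1}$ of $P_\beta'(y)$ is strictly larger than the others, which have size at most $R^{1-k}T^{k-2}$. Hence $|P'_\beta(y)|=|b_k|T^{k-1}>Q/T$. This applies to all $y\in\overline E$ within distance $T/Q$ of $B_{i'}$. By Lemma \ref{vdc}(1) the integral over $B_{i'}$ vanishes, contradicting $\beta\in\mathcal B$.

By \eqref{top-coefficient}, each disc accounts for a set of $\beta\in\mathcal B$ of volume at most $R^{-K}\cdot QR/T$. There are at most $T/R$ discs, so \eqref{level} follows.
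\end{proof}

Let $\mathcal R\subseteq\A^{K(d+1)}_{\overline F}$ be the set of $K$-tuples $\gamma(z)$ of polynomials of degree $\leq d$ such that $\Phi_\sigma(\gamma(z))$ is constant. It is defined by the vanishing of the coefficients of $z,\dots,z^{k_jd}$ in the $j$th entry of $\Phi_\sigma(\gamma(z))$, for each $j$. These are $Kd$ equations of degree at most $k$, so
\begin{equation}\label{degree-R}
\deg\mathcal R\leq k^{Kd}<p .
\end{equation}
Let $\ev\colon\mathcal R\to\A^K$ be the coordinate projection $\gamma\mapsto\gamma(0)$.

\begin{lemma}\label{not-dominant}
Let $\sigma\in\{\pm1\}^K$ be admissible, and let $W$ be an irreducible component of $\mathcal R$ that contains a nonconstant map. Then $\ev\colon W\to\A^K$ is not dominant.
\end{lemma}

\begin{proof}
Suppose it is. The translations $\gamma(z)\mapsto\gamma(z+c)$ form a connected group acting on $\mathcal R$, so they preserve $W$. Since $d<p$, a nonconstant $\gamma$ has $\gamma'\neq0$. Hence $\gamma'(0)\neq0$ for general $\gamma\in W$. By \eqref{degree-R} and Lemma \ref{separable}, we can choose a smooth point $\gamma_0$ of $W$ at which $\gamma_0'(0)\neq0$ and the differential of $\ev$ is surjective.

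Cutting $W$ with hyperplanes through $\gamma_0$ and passing to an open subset, we obtain a smooth variety $Y\ni\gamma_0$ of dimension $K-1$ whose tangent space at $\gamma_0$ maps onto a complement of the line spanned by $\gamma_0'(0)$. Then
\[\Gamma\colon\A^1\times Y\to\A^K,\qquad\Gamma(z,\gamma)=\gamma(z),\]
is \'etale at $(0,\gamma_0)$. All of this is defined over a finite extension of $F$, and hence over a local field $E$.

Use an analytic chart to identify a compact open neighborhood $U$ of $\gamma_0$ in $Y(E)$ with a subset of $E^{K-1}$. Let $\operatorname{Jac}(z,\gamma)$ be the Jacobian determinant of $\Gamma$ in these coordinates; it is a polynomial in $z$. Put $f=\Phi_\sigma(\gamma_0(0))$. After shrinking $U$, we have $\operatorname{Jac}(0,\gamma)\neq0$ and $|\Phi_\sigma(\gamma(0))-f|\leq1$ for all $\gamma\in U$. For $T\geq1$, every point $\mathbf x$ of $\Gamma(B(0,T)\times U)$ then satisfies $|\Phi_\sigma(\mathbf x)-f|\leq1$ and $|\mathbf x|\ll T^d$.

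On the open set where $\Gamma$ is \'etale, its fibers have bounded size. The change of variables formula and Lemma \ref{volume} therefore give
\begin{equation}\label{jacobian}
\int_U\int_{B(0,T)}|\operatorname{Jac}(z,\gamma)|\,dz\,d\gamma\ll(\log T)^3 .
\end{equation}
For each $\gamma\in U$, the inner integral divided by $T$ is a positive constant if $\operatorname{Jac}(z,\gamma)$ is constant in $z$, and tends to infinity otherwise. By Fatou's lemma the left side of \eqref{jacobian} is $\gg T$ for large $T$, a contradiction.
\end{proof}

\begin{prop}\label{hypersurface}
Let $\sigma\in\{\pm1\}^s$ be admissible. There is a nonzero polynomial $G_\sigma\in\overline F[x_1,\dots,x_s]$ of degree $<p$ that vanishes on every $\A^1$-curve of degree $\leq d$ in every fiber of $\Phi_\sigma$.
\end{prop}

\begin{proof}
Suppose $s=K$. For each $W$ as in Lemma \ref{not-dominant}, some nonzero polynomial of degree at most $\deg W$ vanishes on $\ev(W)$. Take the product of these polynomials and use \eqref{degree-R}.

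If $s<K$, then $\phi$ is incomplete, so any extension $\sigma'$ of $\sigma$ to $K$ signs is admissible. Appending $K-s$ arbitrary constants to an $\A^1$-curve in a fiber of $\Phi_\sigma$ gives one in a fiber of $\Phi_{\sigma'}$. So we may take for $G_\sigma$ any nonzero coefficient of $G_{\sigma'}$, viewed as a polynomial in $x_{s+1},\dots,x_K$.
\end{proof}

\section{Counting solutions via bend-and-break}\label{s-count}

Fix a divisor $D$ of degree $<n$ and put $V=H^0(C,\cO(D))$, so that $\dim V\leq n$. Write $\mathbb F=\overline{\mathbb F}_q$. A nonzero element of $V\otimes\mathbb F$ has fewer than $n$ zeroes outside the support of $D$, counted with multiplicity.

Let $X\subseteq\A^s_F$ be defined by finitely many polynomials of degree at most $k$. Call $\tau\in C(\mathbb F)$ \emph{good} if it lies outside the support of $D$ and is not a pole of any coefficient of these polynomials. For good $\tau$, let $X_\tau\subseteq\A^s_{\mathbb F}$ be defined by the same equations with their coefficients evaluated at $\tau$.

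Let $\mathcal M$ be the set of $\mathbf b\in(V\otimes\mathbb F)^s$ that satisfy the equations of $X$. Choose coordinates using an $\Fq$-basis of $V$, and expand the equations in an $\mathbb F$-basis of $\mathbb F(C)$. This exhibits $\mathcal M$ as a closed subset of an affine space of dimension at most $sn$, defined by equations of degree at most $k$. By Lemma \ref{bezout}(1),
\begin{equation}\label{degree-M}
\deg\mathcal M\leq k^{sn}.
\end{equation}

\begin{lemma}\label{bend-and-break}
Let $d\geq1$ and $m=\lceil n/(d+1)\rceil$. Suppose $\mathbf b$ lies on an irreducible component of $\mathcal M$ of dimension $>sm$. Then among any $m$ distinct good points $\tau_1,\dots,\tau_m$ there is one, $\tau$, such that $X_\tau$ contains an $\A^1$-curve of degree $\leq d$ through $\mathbf b(\tau)$.
\end{lemma}

\begin{proof}
Agreeing with $\mathbf b$ at $\tau_1,\dots,\tau_m$ imposes $sm$ linear conditions. So the elements of $\mathcal M$ with this property form an affine algebraic set of positive dimension. Choose a curve in this set and a branch of it at infinity, with local parameter $\pi$. We obtain $\mathbf g\in(V\otimes\mathbb F((\pi)))^s$ that satisfies the equations of $X$, has $\mathbf g(\tau_i)=\mathbf b(\tau_i)$ for all $i$, and has an expansion
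\[\mathbf g=\pi^{-M}\mathbf g_0+\pi^{1-M}\mathbf g_1+\cdots\]
with $M>0$, $\mathbf g_j\in(V\otimes\mathbb F)^s$ and $\mathbf g_0\neq0$.

The vector $\mathbf g_0$ vanishes at each $\tau_i$, because $\mathbf g(\tau_i)$ does not depend on $\pi$. The sum of its orders of vanishing at these points is less than $n$, and $n\leq m(d+1)$. Hence at one of them, $\tau$, its order of vanishing $o$ satisfies $1\leq o\leq d$.

Let $u$ be a local parameter at $\tau$, and expand $\mathbf g=\sum_{j\geq0}\mathbf c_ju^j$ with $\mathbf c_j\in\mathbb F((\pi))^s$. Let $v(\mathbf c_j)$ be the least $\pi$-adic valuation of an entry of $\mathbf c_j$. Then $\mathbf c_0=\mathbf b(\tau)$, and $v(\mathbf c_j)\geq-M$ for all $j$, with equality for $j=o$. So
\[\lambda=\max_{j\geq1}\frac{-v(\mathbf c_j)}{j}\]
exists, is at least $M/o>0$, and is attained only for $j\leq o$.

Substitute $u=\pi^\lambda z$ and put $\varpi=\pi^{1/o!}$. Then $\mathbf g$ becomes a tuple of elements of $\mathbb F[[\varpi]][[z]]$. Its reduction $\gamma(z)$ modulo $\varpi$ is a nonconstant tuple of polynomials of degree at most $o$, with $\gamma(0)=\mathbf b(\tau)$. The coefficients of the equations of $X$ lie in $\mathbb F[[u]]$, so after the substitution they reduce to their values at $\tau$. Thus $\gamma$ satisfies the equations of $X_\tau$.
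\end{proof}

\begin{prop}\label{off-curves}
Let $d\geq1$. The number of $\mathbf b\in V^s\cap X(F)$ that lie on no $\A^1$-curve of degree $\leq d$ in $X$ is at most
\[k^{sn}q^{s\lceil n/(d+1)\rceil}.\]
\end{prop}

\begin{proof}
Let $\mathbf b$ be such a point. The condition that $\mathbf b+\mathbf y_1z+\dots+\mathbf y_dz^d$ satisfy the equations of $X$ is a polynomial system over $F$ in the entries of the $\mathbf y_j$, whose only solution over $\overline F$ is zero. By the Nullstellensatz, a power of each entry lies in the ideal generated by this system. The identities expressing this can be specialized at all but finitely many good $\tau$. For these $\tau$, no $\A^1$-curve of degree $\leq d$ in $X_\tau$ passes through $\mathbf b(\tau)$.

By Lemma \ref{bend-and-break}, $\mathbf b$ therefore lies on a component of $\mathcal M$ of dimension at most $s\lceil n/(d+1)\rceil$. Its coordinates lie in $\Fq$, so the bound follows from \eqref{degree-M} and Lemma \ref{bezout}(2).
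\end{proof}

Combining this with the previous section gives Hypothesis K away from a hypersurface.

\begin{prop}\label{hypothesis-K}
Assume $p>k^K$, and let $\sigma\in\{\pm1\}^s$ be admissible. There is a nonzero $G_\sigma\in\overline F[x_1,\dots,x_s]$ of degree $<p$ such that for all $f\in F^r$,
\[\#\{\mathbf b\in V^s \mid \Phi_\sigma(\mathbf b)=f,\ G_\sigma(\mathbf b)\neq0\}\leq q^KN^\eta .\]
\end{prop}

\begin{proof}
Let $d\geq1$ be the largest integer with $k^{Kd}<p$, so that $\frac1{d+1}\leq K\frac{\log k}{\log p}$. Take $G_\sigma$ from Proposition \ref{hypersurface}, and apply Proposition \ref{off-curves} to $X=\Phi_\sigma^{-1}(f)$. As $s\leq K$, the count is at most
\[k^{Kn}q^{K+\frac{Kn}{d+1}}\leq q^KN^{K\frac{\log k}{\log q}+K^2\frac{\log k}{\log p}}\leq q^KN^\eta.\qedhere\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{intro-curve}]
If $p\leq k^K$ then $\eta>K$, and both bounds follow from $J_s(A)\leq|A|^{2s}$ and $|A|\leq N$. So assume $p>k^K$.

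Write \eqref{system} as $\sum_{i=1}^{2s}\sigma_i\phi(x_i)=0$, with $s$ signs of each kind. Put $w=K$ if $s=K$, and $w=s+1$ if $s<K$ and $\phi$ is incomplete. Let $\mathcal I$ be the collection of $w$-element subsets $I\subseteq\{1,\dots,2s\}$ for which $\sigma_I=(\sigma_i)_{i\in I}$ is admissible. Let $Z\subseteq\A^{2s}_{\overline F}$ be defined by the equations
\[G_{\sigma_I}(\mathbf x_I)=0\qquad(I\in\mathcal I).\]

We claim that $\dim Z\leq s$. Otherwise some $s+1$ of the coordinates are algebraically independent on a component of $Z$. To get a contradiction, it suffices to check that every set of $s+1$ indices contains a member of $\mathcal I$. If $s<K$, the set itself is a member. If $s=K$, the set contains indices of both signs. Deleting one of either sign gives two $K$-element subsets whose sums of signs differ by $2$, and at least one of these sums is nonzero. This proves the claim.

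By Lemma \ref{bezout}(1) we have $\deg Z\leq p^{2s}$, and then Lemma \ref{bezout}(2) gives $|Z\cap A^{2s}|\leq p^{2s}|A|^s$.

A solution outside $Z$ has $G_{\sigma_I}(\mathbf x_I)\neq0$ for some $I\in\mathcal I$. There are at most $4^K-1$ choices for $I$, and $|A|^{2s-w}$ choices for the variables outside $I$. These determine $\Phi_{\sigma_I}(\mathbf x_I)$, so by Proposition \ref{hypothesis-K} there are at most $q^KN^\eta$ choices for $\mathbf x_I$. Altogether
\[J_s(A)\leq q^{2K}|A|^s+(4^K-1)q^KN^\eta|A|^{2s-w},\]
which implies both \eqref{energy-critical} and \eqref{energy-subcritical}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{intro-critical}]
Take $C=\mathbb P^1$ and $D=(n-1)[\infty]$, so that $V=\cP_n$. By orthogonality $\|\cE1_A\|_{2K}^{2K}=J_K(A)$, so \eqref{energy-critical} gives
\[\|\cE1_A\|_{2K}\leq2qN^{\frac\eta{2K}}|A|^{\frac12}.\]

We pass to general coefficients by the usual layer cake argument, as in \cite[\S2]{HW}. Orthogonality also shows $\|\cE c\|_{2K}\leq\|\cE|c|\|_{2K}$, so we may assume $c\geq0$. List its values as $c_1\geq\dots\geq c_N$ and put $c_{N+1}=0$. Then $c=\sum_j(c_j-c_{j+1})1_{A_j}$ for sets $A_j$ of size $j$, and by Cauchy--Schwarz
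\[\sum_{j=1}^N(c_j-c_{j+1})\sqrt j\leq\sum_{j=1}^N\frac{c_j}{\sqrt j}\leq(1+\log N)^{\frac12}\|c\|_2 .\]
The triangle inequality now gives the case $\rho=2K$. Smaller $\rho$ follow by H\"older's inequality, and larger $\rho$ by interpolation with $\|\cE c\|_\infty\leq N^{1/2}\|c\|_2$.
\end{proof}

\section{Removing the loss above the critical exponent}\label{s-lossless}

In this section $\phi_j\in\Fq[t][x]$ has leading coefficient $\ell_j$, and $p>k$. Implied multiplicative constants may depend on $q$, $\phi$ and $\rho$. The parameters $H$ and $T$ are always assumed to be sufficiently large in terms of $q$ and $\phi$. By contrast, the exponent in an expression $H^{O(1)}$ is bounded in terms of $k$ alone.

We write $\|\theta\|$ for the distance from $\theta$ to $\Fq[t]$. The average of $e(\theta a)$ over $a\in\cP_n$ is $1$ if $\|\theta\|<1/N$ and $0$ otherwise. Let
\[S_n(\alpha)=\frac1N\sum_{a\in\cP_n}e(\alpha\cdot\phi(a)).\]
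The first two lemmas are Weyl's inequality. We include proofs because we need a version with no factor $N^\epsilon$.

\begin{lemma}\label{weyl-leading}
Let $1\leq j\leq k$, and let $P\in\Fq((1/t))[x]$ be $\theta x^j$ plus terms of lower degree. Suppose $|\sum_{a\in\cP_n}e(P(a))|\geq N/H$, and that $\log N/\log H$ is sufficiently large in terms of $k$. Then there is a nonzero $h\in\Fq[t]$ with $|h|\leq H^{O(1)}$ and $\|h\theta\|\leq H^{O(1)}N^{-j}$.
\end{lemma}

\begin{proof}
For $j=1$ take $h=1$. For $j\geq2$, Weyl differencing on the group $\cP_n$ shows, since $p\nmid j!$, that a proportion at least $\delta=H^{-2^{j-1}}$ of the tuples in $\cP_n^{j-1}$ satisfy
\begin{equation}\label{multilinear}
\|\theta y_1\cdots y_{j-1}\|<1/N .
\end{equation}
In each variable separately, \eqref{multilinear} defines a subgroup. So the proportion does not decrease when we restrict the variables, one at a time, to subgroups of $\cP_n$. Let $M$ be the least power of $q$ exceeding $j/\delta$. It follows that whenever $U'\subset U\subseteq\cP_n$ are subgroups with $[U:U']=M$, there is a solution of \eqref{multilinear} with all $y_i\in U\setminus U'$.

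First take $U=\{y \mid |y|<M\}$ and $U'=\{0\}$. The product $h$ of the resulting $y_i$ is nonzero, $|h|\leq M^{j-1}$, and $\theta=b/h+\beta$ with $b\in\Fq[t]$ and $|\beta|<1/N$.

Next let $Y$ be the largest power of $q$ with $Y\leq N$ and $|\beta|Y^{j-1}\leq1$. Then $Y\geq N^{1/(j-1)}/q\geq M|h|$. Let $U$ and $U'$ consist of the multiples of $h$ of size less than $Y$ and $Y/M$ respectively. For $y_i\in U$, the left side of \eqref{multilinear} equals $|\beta y_1\cdots y_{j-1}|$. We conclude that $|\beta|(Y/M)^{j-1}<1/N$. In particular $|\beta|(qY)^{j-1}\leq1$, so $Y=N$ by maximality. Thus $|\beta|<M^{j-1}N^{-j}$.
\end{proof}

Let $\mathcal A=(\Fq(t)/\Fq[t])^r\times\Fq((1/t))^r$. We say that $\xi\in\mathcal A$ has \emph{height at most $T$} if it can be written as $(\mathbf b/h,\beta)$ with $\mathbf b\in\Fq[t]^r$, $h\in\Fq[t]$, $0<|h|\leq T$ and $|\beta|\leq T$. The sum or difference of elements of heights at most $T_1$ and $T_2$ has height at most $T_1T_2$. Define a homomorphism $\iota_n\colon\mathcal A\to\mathbb T^r$ by
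\[\iota_n(\mathbf b/h,\beta)=\bigl(b_j/h+\beta_jt^{-nk_j}\bigr)_{1\leq j\leq r}.\]
The images of the elements of small height are the major arcs.

\begin{lemma}\label{weyl}
There is $\kappa\geq1$, depending only on $k$, with the following property. If $N\geq H^\kappa$ and $|S_n(\alpha)|\geq1/H$, then $\alpha=\iota_n(\xi)$ for some $\xi$ of height at most $H^\kappa$.
\end{lemma}

\begin{proof}
We construct a nonzero $h$ with $|h|\leq H^{O(1)}$ and $\|h\alpha_j\|\leq H^{O(1)}N^{-k_j}$ for all $j>i$, by descending induction on $i$. For $i=r$ we take $h=1$, and the case $i=0$ is the lemma.

Suppose $h$ is given for some $i\geq1$. If $a,hy\in\cP_n$, then $\phi_j(a+hy)-\phi_j(a)$ is $hy$ times a polynomial of size $O(N^{k_j-1})$. So we can choose $n'$ with $q^{n'}\geq N/H^{O(1)}$ such that $h\cP_{n'}\subseteq\cP_n$ and, for $j>i$, the function $e(\alpha_j\phi_j(a))$ on $\cP_n$ is constant on cosets of $h\cP_{n'}$. On some coset $a+h\cP_{n'}$, the average of $e(\alpha\cdot\phi)$ has modulus at least $1/H$. Apply Lemma \ref{weyl-leading} on $\cP_{n'}$ to the polynomial $\sum_{j\leq i}\alpha_j\phi_j(a+hy)$, in which $y^{k_i}$ has coefficient $\ell_ih^{k_i}\alpha_i$. If $h'$ is the polynomial it provides, then $h'\ell_ih^{k_i}$ has the required property for $i-1$.
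\end{proof}

Fix $c_0\leq1$, depending on $q$ and $\phi$, so small that for all $n$ and $c$ the function $\cE c$ is constant on cosets of the subgroup
\[\Lambda_n=\{\alpha\in\mathbb T^r \mid \|\alpha_j\|<c_0N^{-k_j}\text{ for all }j\}.\]
This subgroup has measure $\asymp N^{-K}$. The next lemma says that the major arcs look the same at all large scales.

\begin{lemma}\label{scale}
Let $\xi$ have height at most $T$. For $n$ in the range $q^n\geq T^3$, neither the value $S_n(\iota_n(\xi))$ nor the truth of the statement $\iota_n(\xi)\in\Lambda_n$ depends on $n$.
\end{lemma}

\begin{proof}
Write $\xi=(\mathbf b/h,\beta)$. For $a\in\cP_n$ and $x=a/t^n$, the difference between $\beta_jt^{-nk_j}\phi_j(a)$ and $\beta_j\ell_jx^{k_j}$ has size $O(T/N)$, which is less than $1/q$. Thus
\[e(\iota_n(\xi)\cdot\phi(a))=e\Bigl(\frac{\mathbf b\cdot\phi(a)}h\Bigr)\,e\Bigl(\sum_j\beta_j\ell_jx^{k_j}\Bigr).\]
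The first factor depends only on $a\bmod h$. The second depends only on the coefficients of $t^{-1},\dots,t^{-\nu}$ in $x$, for some $\nu$ independent of $n$ with $q^\nu\ll T$. Since $q^{n-\nu}\geq|h|$, these two pieces of data are independent and uniformly distributed as $a$ runs over $\cP_n$. This proves the first claim.

If $h\nmid b_j$, the $j$th entry of $\iota_n(\xi)$ has distance at least $1/T$ from $\Fq[t]$. So $\iota_n(\xi)\in\Lambda_n$ if and only if $h\mid b_j$ and $|\beta_j|<c_0$ for all $j$.
\end{proof}

For points $\alpha^{(1)},\dots,\alpha^{(R)}$ in distinct cosets of $\Lambda_n$, consider the Gram matrix $G$ with entries $S_n(\alpha^{(i)}-\alpha^{(i')})$. Its operator norm is
\begin{equation}\label{gram}
\|G\|=\frac1N\max_{\|c\|_2=1}\sum_{i=1}^R|\cE c(\alpha^{(i)})|^2 .
\end{equation}
We have $\sum_i|\cE c(\alpha^{(i)})|^{2K}\ll N^K\|\cE c\|_{2K}^{2K}$. Since $K\geq 2$, H\"older's inequality and Theorem \ref{intro-critical} give
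\begin{equation}\label{gram-lossy}
\|G\|\ll(1+\log N)N^{\frac\eta K}R^{1-\frac1K}\ll N^\eta R^{1-\frac1K}.
\end{equation}
We now trade the power of $N$ for a small power of $R$.

\begin{lemma}\label{gram-lossless}
For every positive integer $l$ and every such Gram matrix,
\[\|G\|\ll R^{1-\frac1K+\frac1{2l}+6\kappa l\eta}.\]
\end{lemma}

\begin{proof}
As $\|G\|\leq R$, we may assume $R$ is large. Put $T=R^{2\kappa l}$. If $N\leq T^3$ the claim follows from \eqref{gram-lossy}, so assume $N>T^3$.

Let $G'$ be the Hermitian matrix obtained from $G$ by replacing all entries of modulus $<1/R$ with zero. For a set $I$ of indices, let $G_I$ and $G'_I$ be the corresponding principal submatrices. Then $\|G_I-G'_I\|\leq1$ for every $I$.

Writing $v_i$ for the standard basis vectors, we have
\[\|G'\|^{2l}\leq\operatorname{tr}(G')^{2l}=\sum_i\|(G')^lv_i\|_2^2\leq R\,\|(G')^lv_{i_0}\|_2^2\]
for some $i_0$. Join two indices if the corresponding entry of $G'$ is nonzero, and let $I$ be the set of indices at distance at most $l$ from $i_0$ in this graph. Then $(G')^lv_{i_0}=(G'_I)^lv_{i_0}$, so $\|G'\|\leq R^{1/(2l)}\|G'_I\|$. Hence
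\begin{equation}\label{localize}
\|G\|\leq1+R^{\frac1{2l}}(\|G_I\|+1).
\end{equation}

Apply Lemma \ref{weyl} with $H=R$ to each edge of a path from $i_0$ to $i\in I$. We find that $\alpha^{(i)}-\alpha^{(i_0)}=\iota_n(\xi_i)$ with $\xi_i$ of height at most $R^{\kappa l}$. So all differences $\xi_i-\xi_{i'}$ with $i,i'\in I$ have height at most $T$.

Let $n'$ be the least integer with $q^{n'}\geq T^3$. By Lemma \ref{scale} applied to these differences, the points $\iota_{n'}(\xi_i)$ for $i\in I$ lie in distinct cosets of $\Lambda_{n'}$, and their Gram matrix formed with $S_{n'}$ is $G_I$. Using \eqref{gram-lossy} with $n'$ in place of $n$, we get $\|G_I\|\ll T^{3\eta}R^{1-1/K}$. Substituting this in \eqref{localize} finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{intro-lossless}]
Since $\rho>2K$, we can choose $\delta>0$ with $\frac\rho2(\frac1K-\delta)>1$. Fix an integer $l\geq1/\delta$, and assume $p>k$ is so large that $6\kappa l\eta\leq\delta/2$. This condition on $p$ involves only the degrees and $\rho$.

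Let $\|c\|_2=1$, and let $w_1\geq w_2\geq\cdots$ be the values of $|\cE c|$ on the cosets of $\Lambda_n$. Applying \eqref{gram} and Lemma \ref{gram-lossless} to the first $R$ cosets gives $Rw_R^2\ll NR^{1-\frac1K+\delta}$. Therefore
\[\int_{\mathbb T^r}|\cE c|^\rho\ll N^{-K}\sum_Rw_R^\rho\ll N^{\frac\rho2-K}\sum_{R=1}^\infty R^{-\frac\rho2(\frac1K-\delta)}\ll N^{\frac\rho2-K}.\qedhere\]
\end{proof}

\begin{proof}[Proof of Corollary \ref{intro-vinogradov}]
We have $J_s(\cP_n)=\int_{\mathbb T^r}|\cE1|^{2s}$. The diagonal solutions give the lower bound $N^s$, and the integral over $\Lambda_n$ is $\gg N^{2s-K}$. For $s<K$ the upper bound follows from \eqref{energy-subcritical} once $\eta\leq1$. For $s>K$ it follows from Theorem \ref{intro-lossless} with $\rho=2K+2$, together with $|\cE1|\leq N$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ACK}
G.~I. Arkhipov, V.~N. Chubarikov, and A.~A. Karatsuba.
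\newblock {\em Trigonometric Sums in Number Theory and Analysis}.
\newblock De Gruyter, 2004.

\bibitem{BourgainNLS}
J.~Bourgain.
\newblock Fourier transform restriction phenomena for certain lattice subsets and applications to nonlinear evolution equations. I. Schr\"odinger equations.
\newblock {\em Geom. Funct. Anal.}, 3:107--156, 1993.

\bibitem{BourgainKdV}
J.~Bourgain.
\newblock Fourier transform restriction phenomena for certain lattice subsets and applications to nonlinear evolution equations. II. The KdV-equation.
\newblock {\em Geom. Funct. Anal.}, 3:209--262, 1993.

\bibitem{BDG}
J.~Bourgain, C.~Demeter, and L.~Guth.
\newblock Proof of the main conjecture in Vinogradov's mean value theorem for degrees higher than three.
\newblock {\em Ann. of Math.}, 184:633--682, 2016.

\bibitem{HaseLiu}
M.~Hase-Liu.
\newblock The asymptotic in Waring's problem over function fields beyond twice the degree.
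\newblock arXiv:2609.11888, 2026.

\bibitem{Heintz}
J.~Heintz.
\newblock Definability and fast quantifier elimination in algebraically closed fields.
\newblock {\em Theoret. Comput. Sci.}, 24:239--277, 1983.

\bibitem{HH}
K.~Henriot and K.~Hughes.
\newblock Restriction estimates of $\varepsilon$-removal type for $k$-th powers and paraboloids.
\newblock {\em Math. Ann.}, 372:963--998, 2018.

\bibitem{HW}
K.~Hughes and T.~D. Wooley.
\newblock Discrete restriction for $(x,x^3)$ and related topics.
\newblock {\em Int. Math. Res. Not.}, 2022. arXiv:1911.12262.

\bibitem{JL}
Z.~Jelonek and M.~Laso\'n.
\newblock Quantitative properties of the non-properness set of a polynomial map.
\newblock arXiv:1411.5011, 2014. For positive characteristic, see arXiv:1906.06160.

\bibitem{LaiDing}
X.~Lai and Y.~Ding.
\newblock A note on the discrete Fourier restriction problem.
\newblock {\em Proc. Amer. Math. Soc.}, 146:3839--3846, 2018.

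\bibitem{LaiWu}
X.~Lai and H.~Wu.
\newblock An improved estimate for discrete $L^8$ restriction on the cubic curve.
\newblock arXiv:2611.32210, 2026.

\bibitem{Mahler}
K.~Mahler.
\newblock Note on Hypothesis K of Hardy and Littlewood.
\newblock {\em J. London Math. Soc.}, 11:136--138, 1936.

\bibitem{MM}
Y.~Miyaoka and S.~Mori.
\newblock A numerical criterion for uniruledness.
\newblock {\em Ann. of Math.}, 124:65--69, 1986.

\bibitem{Pugin}
T.~Pugin.
\newblock {\em An Algebraic Circle Method}.
\newblock PhD thesis, Columbia University, 2011.

\bibitem{Sawin}
W.~Sawin.
\newblock The asymptotic in Waring's problem over function fields via a singular locus in the circle method.
\newblock arXiv preprint, 2024.

\bibitem{Tao}
T.~Tao.
\newblock The Bochner--Riesz conjecture implies the restriction conjecture.
\newblock {\em Duke Math. J.}, 96:363--375, 1999.

\bibitem{Wooley}
T.~D. Wooley.
\newblock Nested efficient congruencing and relatives of Vinogradov's mean value theorem.
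\newblock {\em Proc. London Math. Soc.}, 118:942--1016, 2019.

\end{thebibliography}

\end{document}
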